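# The Calderón problem for quasilinear conductivities on arbitrary manifolds, without analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Jin showed that, on a simple conformally transversally anisotropic (CTA) manifold, boundary measurements determine the Taylor series at $p=0$ of a conductivity $a(s,x,p)$. We show that on every compact connected manifold with boundary of dimension at least three, they determine the smooth function $a$ itself near $p=0$. The nonlinear part of the conductivity may be fully anisotropic. The main tool is a local rigidity theorem for non-self-adjoint elliptic operators.

## 1. Results

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge3$, with nonempty boundary and outer normal $\mathbf n$. All functions are real. A *flux* is a smooth map $J(s,x,p)\in T_xM$, where $s\in\mathbb R$ and $p\in T_xM$, such that
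$$J(s,x,p)=a^0(s,x)\,p+O(|p|^2),\qquad a^0>0.$$
The main example is $J=a(s,x,p)p$ with $a>0$. For $f$ near a constant, the problem
$$\operatorname{div}J(u,x,\nabla u)=0,\qquad u|_{\partial M}=f$$
has a unique solution $u^f$ near that constant, depending smoothly on $f$. The Dirichlet-to-Neumann (DN) map is $\Lambda_Jf=\langle J(u^f,x,\nabla u^f),\mathbf n\rangle$.

### Previous results

- Chen and Jin [CJ] determine all derivatives of $a(s,x,p)$ at $p=0$ on simple CTA manifolds. This determines $a$ if it is analytic in $p$.
- In Euclidean domains, Cârstea, Feizmohammadi, Kian, Krupchyk and Uhlmann [CFKKU] determine $a$ when it is holomorphic in $p$. Certain analytic anisotropic nonlinearities are treated in [CF].
- Without analyticity, Shankar [Sh] recovers $x$-independent conductivities for small gradients. Hervas and Sun [HS] study fluxes $J(x,p)$ in dimension two.
- For linear equations, recent preprints of OpenAI [O1, O2] determine a smooth metric and a unitary connection from one boundary patch. Chen, Jiang, Liu and Tao [CJLT] determine a potential on any known manifold.

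These linear theorems concern self-adjoint operators. Here they give $a^0$, but the linearization at a nonconstant solution is in general not self-adjoint.

### New results

**Theorem 1.** *Let $J_1,J_2$ be fluxes and $t_0\in\mathbb R$. The following are equivalent.*

1. *$\Lambda_{J_1}=\Lambda_{J_2}$ on a neighbourhood of the constant $t_0$ in $C^\infty(\partial M)$.*
2. *There is $\delta>0$ such that $J_1(s,x,p)=J_2(s,x,p)$ for all $x\in M$ and $|s-t_0|+|p|<\delta$.*

This contains the theorem of [CJ] and removes both its CTA and simplicity assumptions. It recovers the function rather than its Taylor series, and it describes exactly what the germ of the DN map determines. To my knowledge it is new even for scalar conductivities in a Euclidean ball.

For large fields, suppose $J=J(x,p)$ and that $\partial_pJ$ has positive definite symmetric part everywhere. Then smooth solutions are unique, and they exist for an open set of $f\in C^\infty(\partial M)$.

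**Theorem 2.** *Let $J_1,J_2$ be two such fluxes. Let $\mathcal D\ni0$ be a connected open set of boundary values on which both problems have smooth solutions and $\Lambda_{J_1}=\Lambda_{J_2}$. Then for all $f\in\mathcal D$ we have $u_1^f=u_2^f$, and $J_1=J_2$ at every point $(x,\nabla u_1^f(x))$.*

Both results rest on a linear theorem. The DN map of $\mathcal Lv=\operatorname{div}(\gamma\nabla v+bv)$ sends the boundary value of a solution to $\langle\gamma\nabla v+bv,\mathbf n\rangle$. Here $\gamma$ need not be symmetric.

**Theorem 3.** *Let $\mathcal L_1^\nu,\mathcal L_2^\nu$ be sequences of such operators, with smooth coefficients and equal DN maps for each $\nu$. Suppose both converge in $C^\infty(M)$ to the same elliptic operator, which has no zeroth-order term. Then for large $\nu$ there are a diffeomorphism $\Psi$ of $M$ and positive smooth functions $\lambda,\kappa$ such that*
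$$\mathcal L_1^\nu(\lambda\,w\circ\Psi)=\kappa\,(\mathcal L_2^\nu w)\circ\Psi\qquad(w\in C^\infty(M)).\tag{1}$$
*Moreover $(\lambda,\Psi)$ equals $(1,\mathrm{id})$ on $\partial M$ and tends to $(1,\mathrm{id})$ in $C^\infty$.*

### Sources of the method

The strategy of [O1] is to continue a two-variable kernel towards the diagonal, use it to transfer solutions, and close with a superlinear estimate. Our linear argument has the same outline, but uses no theorem of [O1, O2, CJLT]. Their estimates on moving spheres are replaced by Proposition 6. It combines Hörmander's commutator method, minimal representatives as in Berndtsson [Be], and a frequency bound in the spirit of Almgren. Using a second linearization to control a parameter-dependent diffeomorphism goes back to [SU, HS].

## 2. The main linear proposition

An *operator* means $\Delta_{g'}+\beta+q$ with a smooth metric $g'$, vector field $\beta$ and function $q$. Let $\overline N=M\cup(\partial M\times[0,2])$, with interior $N$.

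We work with sequences and suppress the index $\nu$. **Constants are independent of $\nu$, and each assertion is meant for all sufficiently large $\nu$.** For bounded nonnegative sequences, $\alpha\preceq\alpha'$ means that $\alpha\le C_\vartheta(\alpha')^\vartheta$ for every $\vartheta\in(0,1)$.

Let $L_1,L_2$ be operators on $\overline N$ with metrics $g_1,g_2$. Assume they converge in $C^\infty$ to two operators with the same metric $\bar g$ and no zeroth-order terms. Their Dirichlet problems are then uniformly well posed. Let $Q$ be a differential operator of order at most two on $M$, with coefficients bounded in $C^\infty$.

For $h\in C^\infty(M)$ define $\ell h$ by
$$L_1(\ell h)=Qh\ \text{ in }M,\qquad \ell h|_{\partial M}=0,$$
and write $\ell_xh=(\ell h)(x)$. Put
$$H=\{h\in L^2(N):L_2h=0\},\qquad I_k(x)=\{h\in H:h(y)=O(|y-x|^k)\},$$
$$\mu_k=\sup_{x\in M}\big\|\ell_x|_{I_k(x)}\big\|,\qquad \varepsilon=\|g_1-g_2\|_{C^4(\overline N)}.$$

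**Proposition 4.** *Assume that $d(\ell h)=0$ on $\partial M$ for every $h\in H$. Then $\mu_2\preceq\varepsilon(\mu_0+\varepsilon)$. If $g_1=g_2$ and $Q$ has order at most one, then $\mu_1=0$.*

Sections 3–5 prove this. Note that $\ell$ is bounded in $C^\infty(M;H^*)$. By the hypothesis, its extension by zero satisfies $L_1\ell_x=Q_x$ on $N$, where $Q_xh=1_M(x)Qh(x)$.

We use elliptic estimates, unique continuation and three standard facts about solutions. For the last two, see [ARRV].

- **Runge approximation** (Lax, Malgrange [Ma]). If $\Omega\Subset N$ is open and $N\setminus\Omega$ has no compact component, then solutions in $\Omega$ are locally uniform limits of solutions smooth on $\overline N$.
- **Propagation of smallness.** If the open set $Y_0\subset Y$ meets every component of $Y$, and $Y'\Subset Y$, then $\sup_{Y'}|h|\le C\|h\|_{L^2(Y_0)}^\alpha\|h\|_{L^2(Y)}^{1-\alpha}$ for some $\alpha\in(0,1)$.
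- **Three balls.** For small concentric coordinate balls $Y_0,Y',Y$ of radii $r-\delta$, $r+\delta$, $2r$, one can take $\alpha\to1$ as $\delta\to0$. This follows from the Carleman estimate with a fixed radial weight.

**Lemma 5.** *For $x\in M$, every $k$-jet at $x$ satisfying $L_2h=O(|y-x|^{k-1})$ is the jet of an element of $H$. The jet map has right inverses that are bounded in $C^\infty$ as functions of $x$.*

*Proof* (Malgrange's argument). Suppose a functional $\omega$ on $k$-jets at $x$ annihilates all solutions smooth on $\overline N$. The Dirichlet solution of $L_2^tw=\omega$ then has zero Cauchy data on $\partial\overline N$, so it is supported at $x$. By ellipticity it has order at most $k-2$. Hence $\omega$ annihilates all the stated jets.

These jets form a vector bundle. For the limit operator, finitely many solutions span it over $M$. The $L_2$-solutions with the same boundary values converge to them, which gives uniformity. ∎

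## 3. A weighted estimate

Let $\overline\Omega$ be a smooth closed ball on which $\bar g$ has negative sectional curvature and strictly convex boundary. The same then holds for $g_2$. Let $d(x,y)$ be the $g_2$-distance in $\overline\Omega$. The function $\rho=d^2/2$ is smooth, with uniform bounds. Put $\theta=\sigma\rho$, with $\sigma$ large. Gradients, Laplacians and volumes refer to $g_1$ in $x$ and to $g_2$ in $y$.

On $H(\Omega)=\{h\in L^2(\Omega):L_2h=0\}$ set
$$\|h\|_{x,\sigma}^2=\int_\Omega h^2e^{-\theta(x,y)}dy.$$
The same symbol denotes the dual norm. In this section $\ell$ is an arbitrary $H(\Omega)^*$-valued function, and $\|\ell\|_\sigma^2=\int\|\ell_x\|_{x,\sigma}^2dx$.

**Proposition 6.** *Let $X\Subset\Omega$ be open. If $\ell\in W^{2,2}(X;H(\Omega)^*)$ has compact support and $C(1+\varepsilon\sigma)\le\tau\le\sigma$, then*
$$\sigma^2\partial_\sigma\|\ell\|_\sigma^2+\|\nabla\ell\|_\sigma^2\le C\tau^{-1}\|L_1\ell\|_\sigma^2+C\tau\sigma\|\ell\|_\sigma^2.\tag{2}$$

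*Proof.* By mollification we may assume that $\ell$ is smooth. In this proof $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $\iint$ refer to the measure $e^\theta dx\,dy$.

Represent $\ell_xh=\int A(x,y)h(y)\,dy$ with $e^\theta A(x,\cdot)\in H(\Omega)$. For fixed $\sigma$ the inner products depend smoothly on $x$, so $A$ is smooth in $x$ with values in $L^2(\Omega)$. Hilbert space duality gives
$$\begin{gathered}\|\ell\|_\sigma=\|A\|,\qquad \partial_\sigma\|\ell\|_\sigma^2=\iint\rho A^2,\qquad \|\nabla\ell\|_\sigma\le\|\nabla_xA\|,\\ \|L_1\ell\|_\sigma=\inf_{B\in C_c^\infty(X\times\Omega)}\|L_1A+L_2^tB\|.\end{gathered}\tag{3}$$
Here $L_1$ acts in $x$ and $L_2=\Delta_y+\beta+q$ acts in $y$. Fix $B$ and put
$$Z=(Z_1,Z_2)=(\nabla_xA,\nabla_yB),\qquad U=A+B,\qquad F=\Delta_xA+L_2^tB,$$
$$m=n\sigma+\sigma^2d^2,\qquad P_1=e^{-\theta}\Delta_xe^\theta,\qquad P_2=e^{-\theta}L_2e^\theta.$$
Thus $P_1,P_2$ are the formal adjoints of $\Delta_x,L_2^t$, and $P_2A=0$.

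*Geometry.* Let $\Pi$ be parallel transport from $x$ to $y$, and let $D=\Pi Z_1-Z_2$. Let $\rho''$ be the Hessian for $g_2\oplus g_2$. By the second variation formula,
$$\rho''(Z,Z)\ge\int_0^1\big(|\mathcal J'|^2+c\,d^2|\mathcal J^\perp|^2\big),\qquad c>0,$$
where $\mathcal J$ is the Jacobi field with end values $Z_1,Z_2$ and $\perp$ means normal to the geodesic. Together with the first variation formula, this gives
$$|D|^2\le\rho''(Z,Z),\qquad d^2|Z_2^\perp|^2\le C\rho''(Z,Z),\qquad |Z\rho|\le d|D|.\tag{4}$$
We also have $\rho''(Z,Z)=|D|^2+O(d^2|Z|^2)$. Hence $\Delta_y\rho=n+O(d^2)$, and its differential is $O(d)$. Moreover $\Delta_y\rho\ge n$. The same statements hold in $x$ up to $O(\varepsilon)$. In particular
$$m_1=\Delta_x\theta+|\nabla_x\theta|^2,\qquad m_2=\Delta_y\theta+|\nabla_y\theta|^2$$
both equal $m+O(\sigma d^2+\varepsilon m)$.

The identity
$$\|Z_2\|^2=\|Z_2+\tfrac12B\nabla_y\theta\|^2+\iint\big(\tfrac14|\nabla_y\theta|^2+\tfrac12\Delta_y\theta\big)B^2$$
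and its analogue for $A$ give
$$\iint m(A^2+B^2)\le C\|Z\|^2.\tag{5}$$
Define
$$\mathcal P=\|P_1A\|^2+\|P_2B\|^2+4\sigma\iint\rho''(Z,Z),\qquad \mathcal R=\|L_1A+L_2^tB\|^2+(1+\varepsilon\sigma)\|Z\|^2.$$
Then $\|F\|^2\le C\mathcal R$. All errors written $O(\mathcal R)$ below are bounded using (5).

*Step 1: commutators.* Write $e^{\theta/2}\Delta e^{-\theta/2}=S+T$, with $S=\Delta+\frac14|\nabla\theta|^2$ symmetric and $T=-\nabla\theta\cdot\nabla-\frac12\Delta\theta$ antisymmetric. For any weight $\theta$ and compactly supported $u$, in the unweighted measure,
$$\int|(S+T)u|^2-|(S-T)u|^2=\int4\theta''(\nabla u,\nabla u)+\big(\theta''(\nabla\theta,\nabla\theta)-\Delta^2\theta\big)u^2.\tag{6}$$
Take $u=e^{\theta/2}A$ and integrate by parts once more. With $\theta''_{xx}$ the $g_1$-Hessian,
$$\begin{aligned}\|\Delta_xA\|^2-\|P_1A\|^2&=\iint\big[4\theta_{xx}''(Z_1,Z_1)-(\Delta_xm_1)A^2\big]\\&=\iint\big[4\sigma\rho''(Z_1,Z_1)-2n\sigma^2A^2\big]+O(\mathcal R).\end{aligned}$$

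For $L_2^t$, the symmetric part gains $S'=\frac12\beta\theta+q-\frac12\operatorname{div}\beta$, and the antisymmetric part gains $T'=-\beta-\frac12\operatorname{div}\beta$. The new terms in $2[S+S',T+T']$ are a second-order operator with bounded coefficients and multiplication by
$$\tfrac12\beta|\nabla_y\theta|^2+2\nabla_y\theta\cdot\nabla_yS'+2\beta S'=2\sigma\,\beta\theta+O(m).$$
Since $\iint(\beta\theta)B^2=-2\iint B\,\beta\cdot Z_2+O(\|B\|^2)$, we get
$$\|L_2^tB\|^2-\|P_2B\|^2=\iint\big[4\sigma\rho''(Z_2,Z_2)-2n\sigma^2B^2-4\sigma B\,\beta\cdot Z_2\big]+O(\mathcal R).$$

For the cross term, $P_2A=0$ gives $\langle\Delta_xA,L_2^tB\rangle=\langle[P_2,\Delta_x]A,B\rangle$. Insert $P_2=L_2+2\nabla_y\theta\cdot\nabla_y+m_2+\beta\theta$, and integrate by parts to remove the $y$-derivatives from $A$. The result is
$$\begin{aligned}\iint\big[&4\theta''_{xy}(Z_1,Z_2)+2B\,Z_1(\Delta_y\theta-\beta\theta)+2A\,Z_2(\Delta_x\theta)\\&+\big(\Delta_x(\Delta_y\theta-\beta\theta)-2|\theta''_{xy}|^2\big)AB\big]\\=\iint\big[&4\sigma\rho''(Z_1,Z_2)-2n\sigma^2AB+2\sigma B\,\beta\cdot\Pi Z_1\big]+O(\mathcal R).\end{aligned}$$
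Adding the three contributions,
$$\|F\|^2=\mathcal P-2n\sigma^2\|U\|^2+4\sigma\iint B\,\beta\cdot D+O(\mathcal R).$$
By (4) and (5),
$$\mathcal P\le2n\sigma^2\|U\|^2+C(\mathcal P\mathcal R)^{1/2}+C\mathcal R.\tag{7}$$

*Step 2: control of $U$.* Expanding $P_1A+P_2B$ gives the pointwise identity
$$mU=P_1A+P_2B-2\sigma Z\rho+e,\tag{8}$$
where $|e|\le C(|F|+|Z|+m^{1/2}(|A|+|B|)+\varepsilon m|A|)$. Thus $\sigma\iint e^2/m\le C\mathcal R$, and
$$\sigma\iint mU^2\le C(\mathcal P+\mathcal R).\tag{9}$$

Choose $\eta(y)\in C_c^\infty(\Omega;[0,1])$ equal to one near $\overline X$, and pair (8) with $2\sigma\eta^2U$. We have $P_2B=P_2U$. Apply $2kL_2k\le L_2(k^2)+qk^2$ to $k=e^\theta U$ and integrate by parts:
$$2\langle P_2U,\eta^2U\rangle\le\iint\big[\eta^2(\sigma^2d^2-n\sigma)+Cm^{1/2}\big]U^2.$$
For the other terms use
$$2\sigma|P_1A||U|\le|P_1A|^2+\sigma^2U^2,\qquad 4\sigma^2|Z\rho||U|\le4\sigma|D|^2+\sigma^3d^2U^2.$$
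The terms $\sigma^3d^2\eta^2U^2$ cancel. The region $\eta\ne1$, where $m\ge c\sigma^2$, is controlled by (9). We obtain
$$(3n-1)\sigma^2\|U\|^2\le\mathcal P+C\sigma^{-1/2}(\mathcal P+\mathcal R)+C\mathcal R^{1/2}(\mathcal P+\mathcal R)^{1/2}.$$
Since $3n-1>2n$, this and (7) give
$$\mathcal P\le C\mathcal R.\tag{10}$$

*Step 3: use of the negative curvature.* Now put $k=e^\theta B$, $Y=\nabla_y\rho$ and $G=e^{-\theta}Yk$. Integrating $(\Delta_yk)(Yk)e^{-\theta}$ by parts gives the Rellich identity
$$\sigma\|G\|^2=\sigma\|d\,Z_2^\perp\|^2+2\langle e^{-\theta}\Delta_yk,G\rangle+O(\|Z\|^2).$$
Here $\|e^{-\theta}\Delta_yk\|\le\|P_2B\|+C\|Z\|$. So (4) and (10) give $\sigma\|G\|^2\le C\mathcal R$.

Integrating $\operatorname{div}_y(d^2k^2e^{-\theta}Y)$ gives
$$\|\sigma d^2B\|^2\le C\sigma\|d\,B\|^2+4\|G\|^2\le C\mathcal R/\sigma.$$
Hence $\|mB\|^2\le C\sigma\mathcal R$. By (9) and $m\le C\sigma^2$, the same bound holds for $mU$, and therefore for $mA$. It follows that
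$$\|Z_1\|^2=-\langle P_1A,A\rangle+\tfrac12\iint m_1A^2\le C(\sigma\mathcal R)^{1/2}\|A\|.$$
Also $\|D\|^2\le C\mathcal R/\sigma$. So for $\tau\le\sigma$,
$$\|Z\|^2\le C\mathcal R/\tau+C\tau\sigma\|A\|^2.$$
Absorb the term $(1+\varepsilon\sigma)\|Z\|^2$, use (3) and (5), and take the infimum over $B$. ∎

**Lemma 7.** *Let $\tilde\rho$ be bounded in $C^4(\overline\Omega)$, with $\tilde\rho''\ge g_2/2$. For large $\sigma$ and $f\in L^2(\Omega)$, the equation $L_2v=f$ has a solution with $\int v^2e^{-\sigma\tilde\rho}\le C\sigma^{-2}\int f^2e^{-\sigma\tilde\rho}$.*

*Proof.* Use (6) with $\theta=\sigma\tilde\rho$, together with $\int|\nabla u|^2+\frac14|\nabla\theta|^2u^2\ge\frac12\int(\Delta\theta)u^2$. After absorbing lower-order terms,
$$\int(\sigma|\nabla B|^2+\sigma^2B^2)e^\theta\le C\int|L_2^tB|^2e^\theta\qquad(B\in C_c^\infty(\Omega)).$$
Now apply Hahn–Banach. ∎

## 4. Locality

We return to the function $\ell$ of Proposition 4.

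### A conformal normalization

For $\tilde g=e^{2\phi}\bar g$ and a two-plane $\pi$,
$$e^{2\phi}\,\widetilde{\sec}(\pi)=\sec(\pi)-\operatorname{tr}_\pi\phi''-|(\nabla\phi)^{\perp\pi}|^2.\tag{11}$$
Choose $\psi_0\ge0$ on $\overline N$ without critical points, and put $\phi=e^{t\psi_0}$. The right side of (11) is at most $C+Ct\phi-t^2\phi|\nabla\psi_0|^2$, which is negative for large $t$. On $\ker d\psi_0$ the new Hessian of $\psi_0$ is $\psi_0''+t\phi|\nabla\psi_0|^2\bar g>0$. Thus $\psi=e^{t'\psi_0}$ is strictly convex for large $t'$.

Multiplying $L_1,L_2,Q$ by $e^{-2\phi}$ preserves $\ell$ and changes $\varepsilon$ by a bounded factor. So we may assume that **$\bar g$ is negatively curved and $\psi$ is strictly convex without critical points.**

### Carriers and kernels

For $X$ open and $Y$ compact, write $X\prec Y$ if for every $X'\Subset X$ and every neighbourhood $W$ of $Y$,
$$|\ell_xh|\le C\|h\|_{L^2(W)}\qquad(x\in X',\ h\in H).$$
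If also $X\subset Y$, interior estimates give the same bound for $\nabla\ell$. Call $x$ *local* if it has arbitrarily small compact neighbourhoods $Y$ with $X\prec Y$ for some open $X\ni x$. Points outside $M$ are local.

Let $E=\partial M\times(1,2)$, and let $G(z,y)$ now be the Dirichlet Green function of $L_2$ on $N$. Put $K(x,y)=\ell_xG(\cdot,y)$ for $y\in E$. By Runge approximation, on $N\times E$,
$$L_{1,x}K=Q_xG(\cdot,y),\qquad L_{2,y}^tK=0.\tag{12}$$

A sequence of functions is *given* on an open set if, on each relatively compact subset, it is defined for large $\nu$ and uniformly bounded. Extensions are understood in this sense. Call an open set $O\supset E$ *admissible* if each of its components meets $E$.

**Lemma 8.** *For admissible $O$, we have $X\prec N\setminus O$ if and only if $K$ extends to $X\times O$ as a solution of $L_{2,y}^tK=0$.*

*Proof.* Suppose $X\prec N\setminus O$. Represent $\ell_x$ by a uniformly bounded $A_x\in L^2(W)$, where $W$ is a small neighbourhood of $N\setminus O$. By Runge approximation, $\int A_x(z)G(z,y)\,dz$ equals $K$ for $y$ near $\partial\overline N$. Shrinking $W$ and using unique continuation gives the extension on any compact set.

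Conversely, let $\chi\in C_c^\infty(N)$ equal one near $N\setminus O$. The integral $\int K(x,y)L_2(\chi h)\,dy$ is independent of $\chi$. It equals $\ell_xh$ when $\chi=1$ near $N\setminus E$. Choosing $\chi$ supported in $W$ gives the bound. ∎

These extensions are unique, and are continuous in $x$ by propagation of smallness. If $X\cap O\cap M=\emptyset$, they also satisfy the first equation of (12), by unique continuation in $y$.

The next lemma uses the doubly orthogonal basis method of Zahariuta and Zeriahi. Versions of it appear in [O1, CJLT].

**Lemma 9.** *Let $B\subset\mathbb R^n$ be a ball centred at $0$ and $B^+=B\cap\{\xi^n>0\}$. Let $Y_0\subset Y\subset N$ be open, with $Y_0$ meeting every component of $Y$. Suppose $k(\xi,z)$ is given on $(B^+\times Y)\cup(B\times Y_0)$ and is annihilated in each variable by a convergent sequence of operators. Then for each $Y'\Subset Y$, it extends as a solution to $B'\times Y'$ for some ball $B'$ centred at $0$.*

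*Proof.* Shrink $B,Y,Y_0$ to relatively compact subsets, preserving the hypotheses and arranging $Y_0\Subset Y$. Restriction of $L^2$ solutions from $Y$ to $Y_0$ is compact and injective. Choose an orthonormal basis $e_j$ of solutions on $Y$ that is orthogonal on $Y_0$, with norms $s_j$ there. Interior estimates give $s_j\le C_rj^{-r}$ for every $r$. Propagation of smallness gives $|e_j|\le Cs_j^\alpha$ on $Y'$.

The functions $c_j(\xi)=s_j^{-2}\int_{Y_0}ke_j$ are solutions on $B$, bounded by $C/s_j$. On each ball $B_0\Subset B^+$ they equal $\int_Yke_j$, so they are bounded there by $C$. By the three-balls inequality, we can choose $B_0$ and a ball $B_1\supset B_0\cup\{0\}$ on which $|c_j|\le Cs_j^{-\alpha/2}$.

Thus $\sum c_je_j$ converges on $B_1\times Y'$, with a uniform bound. It equals $k$ for $\xi\in B_0$. Unique continuation in $\xi$ gives agreement on both overlaps. ∎

The lemma also applies to (12), with the variables in either order, when the $x$-set and the $y$-set are disjoint. After shrinking them, subtract the solution of the $L_1$-Dirichlet problem on $N$ whose source is $Q_xG(\cdot,y)$ restricted to the $x$-set.

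**Proposition 10.** *Every point is local.*

*Proof.* Otherwise, let $x_0\in M$ maximize $\psi$ on the closure of the nonlocal points. Put $c=\psi(x_0)$ and $S=M\cap\{\psi\le c\}$. All points outside $S$ are local. We show that all points near $x_0$ are local, which is a contradiction. Use coordinates centred at $x_0$ whose last coordinate is $\psi-c$.

*Step 1: $x_0$ is local.* Let $B\Subset W'\Subset W$ be small concentric coordinate balls. The points of $B^+$ are local, so $B^+\prec\overline{W'}$. Hence $K$ is given on
$$\big(B^+\times(N\setminus\overline{W'})\big)\cup(B\times E).$$
Apply Lemma 9 with $Y'\supset N\setminus(E\cup W)$, and then Lemma 8. This gives $B'\prec\overline W$.

*Step 2: for every open $X$, we have $X\prec S\cup(\overline X\cap M)$.* Let $W$ be a neighbourhood of this compact set, and let $\chi\in C_c^\infty(W)$ equal one near the set. The support of $d\chi$ consists of local points. Therefore $\|L_1(\chi\ell h)\|_\infty\le C\|h\|_{L^2(W)}$. The Dirichlet estimate gives the same bound for $\chi\ell h$.

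*Step 3: a carrier that avoids $x_0$.* Put $\psi'=\psi-\zeta$, where the smooth function $\zeta\ge0$ vanishes only at $x_0$. Take $\zeta$ so small that $\psi'$ is strictly convex and $\nabla\psi\cdot\nabla\psi'>0$.

Choose a small geodesic ball $\Omega\ni x_0$ whose centre $o$ has $\psi'(o)<c$. Choose a geodesic ball $W\Subset\Omega$ centred at $x_0$. By Step 1, $V\prec\overline W$ for a neighbourhood $V\subset W$ of $x_0$. Fix $\eta\in C_c^\infty(V)$ equal to one near $x_0$.

The compact set $S\cap\operatorname{supp}d\eta$ lies in $X=\{\psi'<c-\delta\}$ for some $\delta>0$. Let $X'\Subset X\cap V$ be a neighbourhood of it.

By Step 2 and Lemma 8, $K$ extends to $X\times O$, where
$$O=E\cup\{\psi>c,\ \psi'>c-\delta\}.$$
The flow of $\nabla\psi$ shows that $O$ is admissible and that every component of $X$ meets $X\setminus M$. For a small coordinate ball $B$ about $x_0$ we have $B\cap O=B^+$. Also $K$ extends by zero to $(X\setminus M)\times B$. Lemma 9, with the variables exchanged, extends $K$ to $X'\times(O\cup B')$.

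The set $O\cup B'$ contains $E\cup\{\psi'\ge c\}$. By compactness it contains $O'=E\cup\{\psi'>c'\}$ for some $c'<c$. We may take $c'$ larger than $c-\delta$, $\psi'(o)$ and $\min_{\overline W}\psi'$.

Every component of $O'\setminus\overline W$ meets $E$. Otherwise the maximum of $\psi'$ on its closure would occur at a point of $\partial W$ where $\nabla\psi'$ is an inward normal. By convexity that point would minimize $\psi'$ on $\overline W$, contrary to the choice of $c'$.

So the extensions of $K$ to $X'\times O'$ and to $X'\times(N\setminus\overline W)$ agree on their overlap. By Lemma 8,
$$X'\prec Y_*:=\overline W\cap\{\psi'\le c'\},\qquad X'\subset Y_*.$$

*Step 4: shrinking the carriers.* Let $\chi_0$ be a smooth convex function, zero on $(-\infty,c']$ and positive elsewhere. On $\overline\Omega$ put $\tilde g=e^{2t\chi_0(\psi')}\bar g$ with $t>0$, and rescale $L_1,L_2,Q$ accordingly.

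By (11), $\tilde g$ is negatively curved. Convexity and $\psi'(o)<c'$ show that $\chi_0(\psi')$ has nonnegative outward derivative on $\partial\Omega$, so the boundary remains strictly convex. Thus Section 3 applies. Below, balls and norms refer to the rescaled metrics, and constants may depend on $t$.

The set $Y_*$ is $\bar g$-convex and $\tilde g=\bar g$ on it. Its diameter is therefore less than a number $R$ *independent of $t$*.

By Runge approximation and interior regularity, $\eta\ell$ extends to an element of $W^{2,2}(\Omega;H(\Omega)^*)$. Each point of $\operatorname{supp}d\eta$ is local or lies in $X'$. Hence
$$|L_1(\eta\ell)_xh|\le C\|h\|_{L^2(B(x,R))},\qquad\text{so}\qquad \|L_1(\eta\ell)\|_\sigma^2\le Ce^{\sigma R^2/2}.$$
Put $\mathcal N(\sigma)=\|\eta\ell\|_\sigma^2$. Estimate (2), with $\tau=C(1+\varepsilon\sigma)$, gives
$$\mathcal N'\le C(\sigma^{-1}+\varepsilon)\mathcal N+Ce^{\sigma R^2/2}.$$
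Since $\varepsilon\to0$, we get $\mathcal N\le Ce^{\sigma R^2}$ for $\sigma\ge\sigma_0$. Summing $e^{-2\sigma R^2}\|\eta\ell_x\|_{x,\sigma}^2$ over the integers $\sigma\ge\sigma_0$, we find $b$ with
$$\|\eta\ell_x\|_{x,\sigma}\le b(x)e^{\sigma R^2},\qquad \|b\|_{L^2}\le C.\tag{13}$$

Now let $x_1$ be any point with $\psi'(x_1)>c'$ near which $\eta=1$. These points form a neighbourhood of $x_0$. For large $t$, the ball $B(x_1,7R)$ lies in any prescribed neighbourhood of $x_1$.

Take $\chi\in C_c^\infty(B(x_1,5R))$ equal to one on $B(x_1,4R)$. For $x\in B(x_1,R)$ and $h\in H$, Lemma 7 solves $L_2v_\sigma=[L_2,\chi]h$ with
$$\|v_\sigma\|_{x,\sigma}\le Ce^{-2\sigma R^2}\|h\|_{L^2(B(x_1,6R))}.$$
Then $h_\sigma=\chi h-v_\sigma$ lies in $H(\Omega)$, and $\|h-h_\sigma\|_{x,\sigma}=O(e^{-2\sigma R^2})$. By (13), $\ell_xh_\sigma\to\ell_xh$ for almost every $x$. Summing the differences $\ell_x(h_{\sigma+1}-h_\sigma)$ gives
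$$|\ell_xh|\le Cb(x)\|h\|_{L^2(B(x_1,6R))}.$$
Interior estimates turn this $L^2$ bound in $x$ into a uniform bound near $x_1$. So $x_1$ is local. ∎

## 5. Proof of Proposition 4

### Polynomial growth

By Proposition 10, for each fixed small $r$,
$$|\ell_xh|+|\nabla\ell_xh|\le C_r\|h\|_{L^2(B(x,r))}.\tag{14}$$
By Runge approximation these functionals extend to solutions in $B(x,2r)$.

Cover $M$ by finitely many small geodesic balls $\Omega_j$. Take $\eta_j\in C_c^\infty(\Omega_j)$ with $\sum\eta_j=1$ near $M$, and put $\ell_j=\eta_j\ell$.

Let $x\in\operatorname{supp}\eta_i\cap\operatorname{supp}\eta_j$, and let $\omega$ be $\ell_i$ or one of its first derivatives at $x$. We claim that
$$\|\omega\|_{x,\sigma,\Omega_j}\le C\|\omega\|_{x,\sigma,\Omega_i}+C.\tag{15}$$
Take $h\in H(\Omega_j)$ with $\|h\|_{x,\sigma}=1$. Take $\chi\in C_c^\infty(\Omega_i\cap\Omega_j)$ equal to one on a ball of fixed radius about $x$. Caccioppoli's inequality gives $\|[L_2,\chi]h\|_{x,\sigma}\le C\sigma$.

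Subtract from $\rho(x,\cdot)$ a small nonnegative bump that is supported in this ball and positive at $x$. Apply Lemma 7 on $\Omega_i$ with the resulting weight. It gives $L_2v=[L_2,\chi]h$ with
$$\|v\|_{x,\sigma}+\|v\|_{L^2(B(x,2r))}\le C$$
for a fixed $r>0$. Now $\chi h-v\in H(\Omega_i)$ and $\omega h=\omega(\chi h-v)+\omega v$. So (14) proves (15).

Put $\mathcal N=\sum\|\ell_j\|_{\sigma,\Omega_j}^2$ and $\mathcal E=\sum\|\nabla\ell_j\|_{\sigma,\Omega_j}^2$. We have $L_1\ell_j=\eta_jQ+\sum_i[L_1,\eta_j]\ell_i$. Interior estimates at scale $\sigma^{-1/2}$ give $\|Q_x\|_{x,\sigma}^2\le C\sigma^{n+2}$. Thus (2) and (15) yield
$$\sigma^2\mathcal N'+\mathcal E\le C\tau^{-1}(\mathcal E+\mathcal N+\sigma^{n+2})+C\tau\sigma\mathcal N.$$
For $\sigma\le1/\varepsilon$, take $\tau$ to be a large constant and absorb $\mathcal E$. Gronwall's inequality gives
$$\mathcal N(\sigma)\le C\sigma^{C_0}\qquad(\sigma_0\le\sigma\le1/\varepsilon).\tag{16}$$

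### Reduction of the order

Put $\delta=\varepsilon(\mu_0+\varepsilon)$. Call a $C^\infty$-bounded sequence of functions on $M$ *small* if its $L^2$ norm is $\preceq\delta$. By interpolation, all its $C^j$ norms are then $\preceq\delta$. This also applies to Hilbert-valued functions.

By Lemma 5, the orthogonal projection $\Pi_k(x)$ onto $I_k(x)$ is bounded in $C^\infty$. For $h\in I_k(x)$ we have $\|h\|_{x,\sigma}\le C\sigma^{-k/2}\|h\|_{L^2(N)}$. Use (16) with $\sigma=1/\varepsilon$, or with $\sigma\to\infty$ if $\varepsilon=0$. It shows that $\ell\Pi_k$ is small for $k\ge C_0+4$. So $\mu_k\preceq\delta$ for these $k$.

It remains to prove that
$$\mu_{k+1}\preceq\delta\quad\Longrightarrow\quad\mu_k\preceq\delta\tag{17}$$
whenever $k\ge1$ and $Q$ has order at most $k$.

Let $S_k(x)$ be the space of $g_2(x)$-harmonic homogeneous polynomials of degree $k$ in $z\in T_xM$. By Lemma 5, the leading-term map $I_k(x)\to S_k(x)$ has a $C^\infty$-bounded right inverse $R_k(x)$. Define the section $s=\ell R_k$ of $S_k^*$. If $W_x\in I_k(x)$ is a $C^\infty$-bounded section with leading term $p$, then $\ell W-s(p)$ is small.

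In a chart, let $p$ run through a frame of $S_{k+1}$, and put $W=R_{k+1}p$. We have three facts:

- $Q_xW_x=0$, and $\ell W$ is small.
- $\partial_{x^j}W\in I_k(x)$, with leading term $-\partial_{z^j}p$.
- $g_2^{ij}\partial_{x^i}\partial_{x^j}W\in I_k(x)$, because $p$ is harmonic.

In the equation $(L_1\ell)W=0$, replacing $g_1^{ij}$ by $g_2^{ij}$ costs $C\varepsilon\|\ell\|_{C^2}\preceq\delta$. Use
$$(\partial_i\partial_j\ell)W=\partial_i\partial_j(\ell W)-\partial_i(\ell\,\partial_jW)-\partial_j(\ell\,\partial_iW)+\ell\,\partial_i\partial_jW$$
and its first-order analogue. We find that
$$2g_2^{ij}\partial_i\big[s(\partial_{z^j}p)\big]+s(p')\quad\text{is small},\tag{18}$$
where $p'$ is a $C^\infty$-bounded section of $S_k$ depending on $p$.

This is a first-order system for $s$, with the symbol of the conformal Killing equation. Identify $S_k^*$ with the homogeneous polynomials of degree $k$ in $\zeta$ modulo $\zeta\cdot\zeta$. The symbol at $\xi$ is then multiplication by $2\,\xi\cdot\zeta$. It is injective for every nonzero *complex* $\xi$, since $\zeta\cdot\zeta$ is irreducible for $n\ge3$.

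By the Nullstellensatz, the graded cokernel of the transposed symbol vanishes in some degree $r=r(n,k)$. Differentiating (18) therefore expresses all $r$-th derivatives of $s$ as bounded combinations of lower derivatives, plus small terms.

On $\partial M$ we have $s=0$, and the symbol is injective at the conormal. So (18) shows inductively that all derivatives of $s$ are $\preceq\delta$ there. Gronwall's inequality along paths from $\partial M$ gives $\|s\|_\infty\preceq\delta$. This proves (17).

Descending to $k=2$ gives the first assertion. If $g_1=g_2$ and $Q$ has order at most one, then $\delta=0$ and we descend to $k=1$. ∎

## 6. Proof of Theorem 3

Extend the limit operator to $\overline N$ without a zeroth-order term. Use a continuous linear extension operator on the differences of coefficients to extend $\mathcal L_2$ to a convergent sequence $L_2$. For $h\in H$, let $Th$ be the $\mathcal L_1$-solution on $M$ with the same boundary value.

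*Fixing the gauge.* By Lemma 5 there is a convergent tuple $\mathbf h=(h_1,\dots,h_r)$ in $H$ whose 1-jets span at every point of $M$. Then $(\lambda,y)\mapsto\lambda\mathbf h(y)$ is an immersion near $\{1\}\times M$, and $T\mathbf h-\mathbf h\to0$ in $C^\infty$.

The implicit function theorem gives a unique $(\lambda(x),\Psi(x))$ near $(1,x)$ such that
$$T\mathbf h(x)-\lambda(x)\mathbf h(y)\ \perp\ \mathbf h(y),\partial_1\mathbf h(y),\dots,\partial_n\mathbf h(y)\qquad\text{at }y=\Psi(x).\tag{19}$$
This pair tends to $(1,\mathrm{id})$ in $C^\infty$ and equals it on $\partial M$. In particular $\Psi$ is a diffeomorphism of $M$. Define
$$L_1w=\kappa'\,[\mathcal L_1(\lambda\,w\circ\Psi)]\circ\Psi^{-1},$$
choosing $\kappa'>0$ so that $g_1^{ij}(g_2)_{ij}=n$. Extend $L_1-L_2$ by the same extension operator, and put $Q=L_2-L_1$. Then $Q\to0$, and for $h\in H$,
$$\ell h=(\lambda^{-1}Th)\circ\Psi^{-1}-h.$$

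By (19), $\ell_y$ annihilates the span $E_y\subset H$ of $\mathbf h(y)\cdot\mathbf h$ and the $\partial_i\mathbf h(y)\cdot\mathbf h$. The Gram matrix of $\mathbf h(y),\partial_i\mathbf h(y)$ is uniformly invertible. So $H=E_y\oplus I_2(y)$ with bounded projections, and
$$\mu_0\le C\mu_2.$$

*The boundary condition.* Let $y\in\partial M$. If $h\in I_2(y)$, equality of the DN maps shows that $Th$ has zero 1-jet at $y$. So $d(\ell h)(y)=0$. For a smooth section $W_y\in E_y$, differentiate $\ell W=0$ and use $\ell_y=0$. This gives $(d\ell)_yW_y=0$. Thus Proposition 4 applies.

*Conclusion.* On the hyperplane of 2-jets of solutions, $Q_y$ has norm at most $C\|\ell\|_{C^2}$. By the choice of $\kappa'$, it vanishes on the transversal jet of $|z-y|_{g_2(y)}^2$. Hence $\|Q\|_{C^0}\le C\|\ell\|_{C^2}$, and interpolation gives $\varepsilon\preceq\mu_0$.

Proposition 4 now yields $\mu_0\preceq\mu_0^2$, so $\mu_0\le C\mu_0^{3/2}$. Since $\mu_0\to0$, we have $\mu_0=0$ for large $\nu$. Then $Q=0$, which is (1). ∎

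## 7. The nonlinear problem

For $i=1,2$, let $v^i_\varphi=D_fu_i^f[\varphi]$ and $w^i_{\varphi\varphi'}=D_f^2u_i^f[\varphi,\varphi']$. The function $v^i_\varphi$ has boundary value $\varphi$ and is annihilated by
$$\mathcal L_i^fv=\operatorname{div}(\partial_pJ_i\,\nabla v+\partial_sJ_i\,v),$$
with coefficients evaluated along $u_i^f$. If the nonlinear DN maps agree near $f$, so do those of $\mathcal L_1^f$ and $\mathcal L_2^f$.

**Lemma 11.** *If the DN maps agree near a constant $s$, then $a_1^0(s,\cdot)=a_2^0(s,\cdot)$.*

*Proof.* Write $a_i=a_i^0(s,\cdot)$, so that $\mathcal L_i^s=\operatorname{div}(a_i\nabla)$. The principal symbol $a_i|\xi|$ of the DN map gives $a_1=a_2$ on $\partial M$. Extend $g$ and $a_i$ to $\overline N$. Proposition 4 applies to the constant sequences $L_i=a_i^{-1}\operatorname{div}(a_i\nabla)$ and $Q=L_2-L_1$. It gives $\ell_xh=h(x)\,\ell_x1=0$. Thus $\nabla\log(a_2/a_1)\cdot\nabla h=0$ for all $h\in H$. By Lemma 5, $a_1=a_2$. ∎

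**Lemma 12.** *Suppose the DN maps agree near $f_0$, and $\mathcal L_1^{f_0}=\mathcal L_2^{f_0}$ has no zeroth-order term. For $f$ near $f_0$ there is a unique pair $(\lambda_f,\Psi_f)$ near $(1,\mathrm{id})$ such that*
$$v^1_\varphi=\lambda_f\,v^2_\varphi\circ\Psi_f\qquad\text{for all }\varphi.\tag{20}$$
*It is smooth along finite-dimensional families of $f$, and:*

*(a) at an interior point $x$, $D_f\Psi_f(x)[\varphi]=0$ whenever $v^1_\varphi(x)=0$;*

*(b) if $(\lambda_f,\Psi_f)=(1,\mathrm{id})$, then $\mathcal L_1^f=\mathcal L_2^f$.*

*Proof.* The space $C^\infty(\partial M)$ is metrizable. So Theorem 3 gives (1), and hence (20), throughout a neighbourhood of $f_0$. Choose finitely many $\varphi_j$ whose solutions span all 1-jets. The map $(\lambda,y)\mapsto(\lambda v^2_{\varphi_j}(y))_j$ is an immersion, uniformly in $f$. This gives uniqueness and smoothness.

(a) Differentiate (20) in the direction $\varphi'$, denoting this derivative by a dot:
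$$w^1_{\varphi\varphi'}-\lambda\,w^2_{\varphi\varphi'}\circ\Psi=\dot\lambda\,v^2_\varphi\circ\Psi+\lambda\,dv^2_\varphi(\dot\Psi).\tag{21}$$
At $x$, the right side depends on $\varphi$ only through the 1-jet $j_xv^1_\varphi$. The left side is symmetric in $\varphi,\varphi'$. So both sides equal $\Sigma_x(j_xv^1_\varphi,j_xv^1_{\varphi'})$, for a smooth symmetric bilinear form $\Sigma$ on 1-jets. Let $\Sigma'$ be its restriction to jets with value zero.

Choose coordinates in which the principal matrix of $\mathcal L_1^f$ at $x$ is the identity. By Lemma 5 we can take $\varphi'=\varphi$ with $j_xv^1_\varphi=0$ and any prescribed trace-free Hessian $\mathsf H$.

The function $\mathcal L_i^fw^i_{\varphi\varphi}$ is the divergence of an expression quadratic in $jv^i_\varphi$. It therefore vanishes at $x$ for $i=1$, and at $\Psi(x)$ for $i=2$. Applying $\mathcal L_1^f$ to (21) and using (1), we get
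$$\operatorname{tr}(\Sigma'\mathsf H^2)=0.$$
Take $\mathsf H=e\otimes e-e'\otimes e'$ with $e,e'$ orthonormal. Then $\Sigma'$ has zero trace on every two-plane. Since $n\ge3$, it follows that $\Sigma'=0$.

Consequently $dv^2_\varphi(\dot\Psi)=0$ whenever $v^1_\varphi(x)=v^1_{\varphi'}(x)=0$. The covector $dv^2_\varphi$ is arbitrary, so $\dot\Psi(x)=0$.

(b) By (1), $\mathcal L_1^f=\kappa\mathcal L_2^f$. Take $\varphi\not\equiv0$ vanishing on a small boundary patch. By unique continuation, $\partial_{\mathbf n}v_\varphi\ne0$ on a dense subset of that patch. Equality of the DN maps then shows that the coefficients $\langle\partial_pJ_i\,\mathbf n,\mathbf n\rangle$ agree there. Hence $\kappa=1$ on $\partial M$.

Both operators are in divergence form, so $(\mathcal L_2^f)^t(\kappa-1)=0$. Dirichlet uniqueness gives $\kappa=1$. ∎

**Proof of Theorem 1.** Statement 2 implies statement 1 by continuity and uniqueness of small solutions.

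Assume statement 1. By Lemma 11, Lemma 12 applies at $f_0=t_0$, and $\Psi_s=\mathrm{id}$ for all constants $s$ near $t_0$.

Fix an interior point $x$ and $f$ sufficiently near $t_0$. The derivative $\partial_su_1^{s+r(f-t_0)}(x)$ is uniformly close to one. So there is a smooth path
$$f_r=s(r)+r(f-t_0),\qquad 0\le r\le1,\quad s(1)=t_0,$$
along which $u_1^{f_r}(x)$ is constant. The path stays near $t_0$, uniformly in $x$.

By Lemma 12(a), $\Psi_{f_r}(x)$ is constant, and so equals $x$. By (20), $u_2^{f_r}(x)$ is also constant. At $r=0$ both solutions equal $s(0)$. Hence $u_1^f=u_2^f$ for all $f$ near $t_0$.

It follows that $v^1_\varphi=v^2_\varphi$, and Lemma 12(b) gives $\mathcal L_1^f=\mathcal L_2^f$. Thus $\partial_p(J_1-J_2)$ is antisymmetric at all points $(u^f(x),x,\nabla u^f(x))$. By Lemma 5 and the submersion theorem, these points fill a set $\{|s-t_0|+|p|<\delta\}$.

For fixed $(s,x)$, the map $p\mapsto J_1-J_2$ is therefore a Euclidean Killing field on a ball, and so is affine. By Lemma 11 it is $O(|p|^2)$. Hence it vanishes. ∎

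**Proof of Theorem 2.** The set $\mathcal A=\{f\in\mathcal D:\mathcal L_1^f=\mathcal L_2^f\}$ is closed in $\mathcal D$, and it contains $0$ by Lemma 11.

Apply Lemma 12 at a point of $\mathcal A$. Adding a constant to $f$ does not change the linearized operators, and constants solve them. So $\lambda_f=1$ and $D_f\Psi_f[1]=0$. Part (a), applied to $\varphi-v^1_\varphi(x)$, gives $D_f\Psi_f=0$. Thus $\Psi_f=\mathrm{id}$ nearby, and part (b) shows that $\mathcal A$ is open.

Hence $\mathcal A=\mathcal D$, and integration from $f=0$ gives $u_1^f=u_2^f$. For each interior $x$, the set $\{\nabla u^f(x):f\in\mathcal D\}$ is connected, contains $0$, and is open by Lemma 5. On it $J_1-J_2$ is a Killing field that is $O(|p|^2)$, so it vanishes. Boundary points follow by continuity. ∎

**Remark (unknown metric).** Suppose $J_i=a_i(s,x,p)p$ is defined using an unknown metric $g_i$, and the DN maps agree near $t_0$ as densities. If one accepts [O1], a boundary-fixing diffeomorphism identifies the metrics $a_i(t_0,\cdot,0)^{2/(n-2)}g_i$. Theorem 1 then shows that this same diffeomorphism identifies the nonlinear conductivities near $s=t_0$, $p=0$.
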